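\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\kb}{{\cal B}}
\newcommand{\kf}{{\cal F}}
\newcommand{\km}{{\cal M}}
\newcommand{\ko}{{\cal O}}
\newcommand{\kw}{{\cal W}}
\newcommand{\kx}{{\cal X}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\rep}{mod}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}

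\begin{document}

\title{{\Large\bf Representation type of Cohen--Macaulay algebras\\
and log canonical thresholds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

Representation type behaves like an invariant of singularities. It can only
become worse under specialization, as was shown by Gabriel \cite{Ga} and
Gei{\ss} \cite{Ge} for finite--dimensional algebras, by Kn\"orrer \cite{Kn} for
curve singularities, and by Drozd and Greuel \cite{DG3} for non--commutative
one--dimensional Cohen--Macaulay algebras. Moreover, the known lists of tame
commutative rings are closely related to the lists of log canonical
singularities (cf.\ \cite{DG2}, \cite{DGK}).

For an arbitrary algebra, however, no singularity was known to govern its
representation type. The explicit criteria of tameness apply to special classes,
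such as curve singularities \cite{DG2} or strongly simply connected algebras
\cite{BPS}. The general ones, such as the criterion of Chen, Chen, Wen and Xia
by the Auslander--Reiten translation \cite{CCWX}, refer to all indecomposable
modules.

In this paper we construct such singularities. Let $\Lambda$ be a complete
one--dimensional Cohen--Macaulay algebra over an algebraically closed field, not
necessarily commutative. Choose a hereditary overring $\Gamma\ne\Lambda$ and a
$\Gamma$--ideal $I\subset\Lambda$ of finite codimension. An $m\times m$ matrix
$T$ over $\Gamma/I$ gives a linear map $(\Gamma/I)^m\to(\Gamma/\Lambda)^m$,
$v\mapsto vT$. Its maximal minors generate an ideal $\fa_m$ on the affine space
of all $T$. We prove, in every characteristic, that the log canonical thresholds
of these ideals satisfy
\[
\lim_{m\to\infty}\bigl(\lct(\fa_m)-m\bigr)=
\begin{cases}
1/d_{\max} & \text{if $\Lambda$ is of finite type,}\\
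0 & \text{if $\Lambda$ is tame of infinite type,}\\
-\infty & \text{if $\Lambda$ is wild,}
\end{cases}
\]
where $d_{\max}$ is the largest value of $\dim\Gamma M/M$ for an indecomposable
lattice $M$. The sequence is non--increasing, so {\em $\Lambda$ is tame if and
only if all the ideals $\fa_m^m$ are log canonical} (cf.\ Theorem \ref{main}).
The same holds for every finite--dimensional algebra $A$, with the maximal minors
of generic rectangular matrices over $A$ (cf.\ Theorem \ref{alg}), and there is a
version for bimodules.

Each single threshold has an exact meaning (cf.\ Theorem \ref{formula}). It
measures the number of parameters of all lattices, of whatever rank, which can be
generated by $m$ elements with the help of one topologically nilpotent
endomorphism. In characteristic $0$ this gives a semicontinuity theorem which,
unlike that of \cite{DG3}, treats infinitely many ranks at once (cf.\ Theorem
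\ref{semi}). It also makes birational geometry available for tame algebras whose
modules have not been classified. For instance, over any tame algebra in
characteristic $0$ the components of dimension $n^2$ of the variety of
$n$--dimensional modules are seminormal, with Du Bois singularities (cf.\ Theorem
\ref{DB}). Normality of components of this kind has been studied for special
classes, for example for special biserial algebras in \cite{CCKW}.

The proof combines three known ideas. Counting modules together with a nilpotent
endomorphism comes from the work of Kac \cite{Ka} and Hua \cite{Hu} on quivers.
Counting modules as cokernels of matrices is the method of Friedman and
Washington \cite{FW}; for the ordinary generic matrix the corresponding spaces of
arcs were studied by Docampo \cite{Do}. Finally, the theorem of Musta\c{t}\u{a}
\cite{Mu} expresses thresholds through arcs.

We do not prove that tameness is an open condition, which is the problem raised
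in \cite{DG3}. In characteristic $0$ our results reduce it to finding a bound for
$m$, with no bound on the rank of the lattices (cf.\ the remark at the end).

\section{Nilpotent endomorphisms}

Throughout, $k$ is an algebraically closed field, varieties are reduced and
modules are left modules. We often use the following rule. If a morphism maps a
constructible set $U$ onto a set $V$ and all fibres of $U\to V$ have dimension
$c$, then $\dim U=\dim V+c$.

All our classification problems have the following form. We are given a
finite--dimensional algebra $E$, an action of its group of units $G$ on a variety
$Z$, and a $G$--stable closed subset of $Z\times E$ whose fibre over each point
$z$ is a subalgebra $\End z\subset E$. The stabilizer of $z$ is the group of
units of $\End z$. Denote by $\Nil z$ the set of nilpotent elements of $\End z$,
and by $s(z)$ the number of terms in a decomposition of $1\in\End z$ into
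primitive orthogonal idempotents. Thus $s(z)$ is the number of indecomposable
summands of $z$.

\begin{lemma}\label{nil}
The variety $\Nil z$ is irreducible of dimension $\dim\End z-s(z)$.
\end{lemma}

{\bf Proof:} Write $\End z/\rad\End z=\prod_iM_{n_i}(k)$, so that
$s(z)=\sum_in_i$. The nilpotent matrices in $M_{n_i}(k)$ form an irreducible
variety of codimension $n_i$, and $\Nil z$ is the preimage of the product of
these varieties, q.e.d.

\medskip
In particular, the functions $\dim\End z$ and $s(z)$ are constructible.

\begin{definition}
A {\bf stratum} is an irreducible, locally closed, $G$--stable subset
$S\subset Z$ on which $\dim\End z$ and $s(z)=s(S)$ are constant. Its {\bf number
of parameters} is $p(S)=\dim S-\dim Gz$, where $z\in S$.
\end{definition}

Every orbit is a stratum. As $G$ is connected, every $G$--stable constructible
set is a finite union of strata.

\begin{proposition}\label{inertia}
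Let $U$ be a non--empty $G$--stable open subset of the variety
$\{(z,\nu)\mid z\in Z,\ \nu\in\Nil z\}$. Then
\[
\dim U=\dim G+\max_S\,\bigl(p(S)-s(S)\bigr),
\]
where $S$ runs through the strata contained in the projection of $U$ to $Z$.
\end{proposition}

{\bf Proof:} Let $S$ be such a stratum and $z\in S$. The fibre of $U$ over $z$ is
open and non--empty in $\Nil z$, so it has dimension $\dim\End z-s(S)$ by Lemma
\ref{nil}. On the other hand, $\dim S=p(S)+\dim G-\dim\End z$. Hence the part of
$U$ over $S$ has dimension $\dim G+p(S)-s(S)$. Finitely many such parts cover
$U$, q.e.d.

\section{Arcs and thresholds}

Let $Y$ be a finite--dimensional vector space, considered as a variety, and $\fa$
a non--zero proper ideal of $k[Y]$.

\begin{definition}
The {\bf log canonical threshold} of $\fa$ is
\[
\lct(\fa)=\inf_D\,\frac{k_D+1}{\ord_D\fa}.
\]
Here $D$ runs through the prime divisors with $\ord_D\fa>0$ on normal varieties
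$Y'$ with a birational morphism $Y'\to Y$, and $k_D$ is the coefficient of $D$ in
$K_{Y'/Y}$. We call $\fa^c$ {\bf log canonical} if $c\le\lct(\fa)$.
\end{definition}

An {\bf arc} is an element $T\in Y[[t]]$, and $\ord_T\fa$ is the least order of a
series $h(T)$ with $h\in\fa$. A {\bf cylinder} $C$ is the preimage in $Y[[t]]$ of
a constructible subset $C_N\subset Y[[t]]/t^NY[[t]]$ for some $N$. Its codimension
is $N\dim Y-\dim C_N$, which does not depend on $N$. The empty set has infinite
codimension. We need the following known facts.

\begin{theorem}\label{must}
\begin{enumerate}
\item[(a)] {\rm(\cite{Mu}; for positive characteristic \cite{Zh})}
\[
\lct(\fa)=\inf_{d\ge1}\ \frac{\codim\{T\mid\ord_T\fa\ge d\}}{d}.
\]
\item[(b)] {\rm\cite{Mu}} If {\rm char}\,$k=0$, this infimum is attained.
\item[(c)] {\rm(\cite{Mu}, \cite[\S9.5.D]{La})} Let {\rm char}\,$k=0$ and let
$\fa(x)$, $x\in X$, be an algebraic family of non--zero proper homogeneous ideals
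of $k[Y]$. Then every point $x_0\in X$ has a neighbourhood on which
$\lct\fa(x)\ge\lct\fa(x_0)$.
\end{enumerate}
\end{theorem}

Assertion (c) is usually stated for the threshold at the origin. For a
homogeneous ideal this is the global threshold, as the locus where $\fa^c$ is not
log canonical is a closed cone.

\begin{lemma}\label{exact}
Let $h\in k[Y]$ be non--zero and
$C(d,e)=\{T\mid\ord_T\fa=d,\ \ord h(T)=e\}$. Then
\[
\lct(\fa)=\inf_{d\ge1,\;e\ge0}\ \frac{\codim C(d,e)}{d},
\]
and the infimum is attained if {\rm char}\,$k=0$.
\end{lemma}

{\bf Proof:} First we show that, for any ideal $\fb\ne0$, a non--empty cylinder
$C$ contains a cylinder of the same codimension on which $\ord_T\fb$ is finite
and constant. We may suppose that $C_N$ is irreducible and locally closed. If
$T\in C$, then $T+t^Ny\in C$ for all $y\in Y$, and $\fb$ has finite order along
this arc for general $y$. Let $b$ be the least order of $\fb$ on $C$. For
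$N'>\max(N,b)$ the condition $\ord_T\fb=b$ defines a non--empty open subset of the
irreducible variety $C_{N'}$. This is the required cylinder.

Apply this to $C=\{T\mid\ord_T\fa\ge d\}$, first with $\fa$ and then with $(h)$.
We obtain $d'\ge d$ and $e$ such that $\codim C(d',e)\le\codim C$. Conversely,
$C(d,e)\subset C$ for every $e$. It remains to use Theorem \ref{must}, q.e.d.

\medskip
Our ideals arise as follows. Let $L(T):k^a\to k^b$ be a linear map which depends
linearly on $T\in Y$ and is surjective for some $T$. Its $b\times b$ minors
generate a non--zero homogeneous ideal $\fa$, the {\bf ideal of maximal minors}.
By the theory of elementary divisors, for every arc $T$
\begin{equation}\label{order}
\ord_T\fa=\dim_k\Coker\bigl(L(T):k[[t]]^a\to k[[t]]^b\bigr).
\end{equation}

\section{Sandwiched modules as cokernels}

Let $F$ be a finite--dimensional algebra and $B\ne F$ a subalgebra.

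\begin{definition}
A {\bf sandwich} is a pair $M\subset Q$, where $Q$ is a finitely generated
projective $F$--module and $M$ is a $B$--submodule with $FM=Q$. Put
$d(M)=\dim Q/M$ and $\End M=\{f\in\End_FQ\mid fM\subset M\}$. The {\bf width} of
$M$ is the least $m$ such that $M$ is generated by $m$ elements as a
$B[\nu]$--module for some nilpotent $\nu\in\End M$.
\end{definition}

The sandwiches with given $Q$ and $d$ form a locally closed subset $Z(Q,d)$ of a
Grassmannian. With $E=\End_FQ$ and $G=\Aut_FQ$ we are in the situation of \S1.
For a stratum $S\subset Z(Q,d)$ put $d(S)=d$, and say that $S$ has width $\le m$
if all its points do.

A bound on the width does not bound the dimension. For example, take a family of
sandwiches over $k[[t]]$ whose special member has $m$ generators over $B$. Its
reduction modulo $t^n$ has width $\le m$ for every $n$.

Write the elements of $F^m$ as rows and put $Y_m=M_m(F)$. Denote by $\fa_m$ the
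ideal of maximal minors of
\[
L(T):F^m\longrightarrow(F/B)^m,\qquad v\longmapsto vT+B^m\qquad(T\in Y_m).
\]
This map is surjective for $T=1$. Put
\[
\theta_m(B,F)=\lct(\fa_m)-m .
\]
For an arc $T\in M_m(F[[t]])$ let $Q_T=F[[t]]^m/F[[t]]^mT$, and let $M_T$ be the
image of $B[[t]]^m$ in $Q_T$. Let $h(T)$ be the determinant of the linear map
$v\mapsto vT$ of $F^m$. By (\ref{order}),
\begin{equation}\label{two}
\ord h(T)=\dim Q_T,\qquad\ord_T\fa_m=\dim Q_T/M_T .
\end{equation}

\begin{lemma}\label{proj}
\begin{enumerate}
\item[(a)] If $h(T)\ne0$, then $Q_T$ is projective over $F$. Hence
$M_T\subset Q_T$ is a sandwich.
\item[(b)] Let $Q$ be a finite--dimensional $F[[t]]$--module which is projective
over $F$. Then the kernel $K$ of any epimorphism $F[[t]]^m\to Q$ is free of rank
$m$.
\end{enumerate}
\end{lemma}

{\bf Proof:} (a) The matrix $T$ is invertible over $F((t))$. So it acts
injectively both on $F[[t]]^m$ and on $(F/\rad F)[[t]]^m$. As $F[[t]]$ is flat
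over $F$, this gives $\Tor_1^F(F/\rad F,Q_T)=0$, and $Q_T$ is projective.

(b) Let $\nu$ be the action of $t$ on $Q$. The sequence
\[
0\longrightarrow Q[[t]]\xrightarrow{\;t-\nu\;}Q[[t]]\longrightarrow Q
\longrightarrow0
\]
is a projective resolution over $F[[t]]$. By Schanuel's lemma,
$K\oplus Q[[t]]\simeq F[[t]]^m\oplus Q[[t]]$. The Krull--Schmidt theorem holds
for finitely generated $F[[t]]$--modules, so we may cancel $Q[[t]]$, q.e.d.

\begin{proposition}\label{codim}
Let $Q$ be a finitely generated projective $F$--module and let $C(Q,d)$ be the
set of arcs $T$ such that $Q_T\simeq Q$ over $F$ and $\ord_T\fa_m=d$. Then
$C(Q,d)$ is a cylinder and
\[
\codim C(Q,d)=md+\min_S\,\bigl(s(S)-p(S)\bigr),
\]
where $S$ runs through the strata of width $\le m$ in $Z(Q,d)$.
\end{proposition}

{\bf Proof:} If there are no such strata, both sides are infinite. Otherwise put
$e=\dim Q$. Let $\kx$ be the variety of triples $(M,\nu,\mu)$, where
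$M\in Z(Q,d)$, $\nu\in\Nil M$, and $\mu\in M^m$ generates $M$ over $B[\nu]$. It is
open in a vector bundle of rank $m(e-d)$ over the variety of pairs $(M,\nu)$.
Hence its image in that variety is open, and Proposition \ref{inertia} gives
\begin{equation}\label{dimX}
\dim\kx=\dim G+\max_S\,\bigl(p(S)-s(S)\bigr)+m(e-d).
\end{equation}

A point of $\kx$ makes $Q$ into an $F[[t]]$--module, with $t$ acting as $\nu$.
Since $FM=Q$, the tuple $\mu$ defines an epimorphism $F[[t]]^m\to Q$. Let $K$ be
its kernel. Fix $N>e$. As $\nu^e=0$, we have $t^NF[[t]]^m\subset tK$. By
Nakayama's lemma, the condition that the rows of an arc $T$ generate $K$
therefore depends only on $T$ modulo $t^N$. Denote by $\kw$ the set of all
$(M,\nu,\mu,T\bmod t^N)$ satisfying this condition. We compute $\dim\kw$ in two
ways.

The fibre of $\kw$ over a point of $\kx$ is an open subset of
$(K/t^NF[[t]]^m)^m$, and it is non--empty by Lemma \ref{proj}(b). Thus $\kw$ is
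open in a vector bundle over $\kx$, and
\[
\dim\kw=\dim\kx+m(mN\dim F-e)=\dim\kx+N\dim Y_m-me .
\]
Now fix $T$. A point of $\kw$ over $T\bmod t^N$ is the same as an
$F$--isomorphism $Q_T\to Q$: the triple $(M,\nu,\mu)$ is the image of $M_T$, of
$t$ and of the standard generators. By (\ref{two}), such a point exists exactly
when $T\in C(Q,d)$, and then the fibre is a single $G$--orbit with trivial
stabilizer. So $C(Q,d)$ is a cylinder, of codimension
\[
N\dim Y_m-(\dim\kw-\dim G)=me+\dim G-\dim\kx .
\]
Substituting (\ref{dimX}) we obtain the claim, q.e.d.

\begin{theorem}\label{formula}
For every $m\ge1$,
\[
\theta_m(B,F)=\inf_S\ \frac{s(S)-p(S)}{d(S)},
\]
where $S$ runs through all strata of sandwiches of width $\le m$ with
$d(S)\ge1$. If {\rm char}\,$k=0$, the infimum is attained. In particular, the
sequence $\theta_m(B,F)$ is non--increasing.
\end{theorem}

{\bf Proof:} By (\ref{two}) and Lemma \ref{proj}(a), the cylinder $C(d,e)$ of
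Lemma \ref{exact} is the union of the $C(Q,d)$ over the finitely many projective
modules $Q$ of dimension $e$. Apply Lemma \ref{exact} and Proposition
\ref{codim}, q.e.d.

\section{Cohen--Macaulay algebras}

Let $R$ be a complete local noetherian $k$--algebra of dimension one with residue
field $k$. A {\bf CM--algebra} is an $R$--algebra $\Lambda$ without nilpotent
ideals which is a maximal Cohen--Macaulay $R$--module. These are the complete
CM--algebras of \cite[\S2]{DG3}, to which we refer for the following notions. A
{\bf lattice} is a $\Lambda$--module which is maximal Cohen--Macaulay over $R$. An
{\bf overring} is a ring $\Gamma\supset\Lambda$ which lies in the ring of
fractions of $\Lambda$ and is finitely generated as a $\Lambda$--module.
Hereditary overrings always exist. We suppose that $\Lambda$ itself is not
hereditary, since otherwise all lattices are projective.

Let $\Gamma\ne\Lambda$ be an overring and $I\subset\Lambda$ a two--sided
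$\Gamma$--ideal of finite codimension. Put $B=\Lambda/I$, $F=\Gamma/I$ and
$\theta_m(\Lambda,\Gamma)=\theta_m(B,F)$. If $I$ is made smaller, $\fa_m$ is
replaced by its inverse image under a linear projection. So
$\theta_m(\Lambda,\Gamma)$ does not depend on $I$, and we may suppose that
$I\subset\rad\Gamma$. The next reduction goes back to Green and Reiner \cite{GR}.

\begin{proposition}\label{GR}
The rule $M\mapsto(M/IM\subset\Gamma M/IM)$ is a bijection between the isomorphism
classes of lattices $M$ with $\Gamma M$ projective over $\Gamma$ and those of
sandwiches. It preserves the number of indecomposable summands. If $\Gamma$ is
hereditary, it applies to all lattices.
\end{proposition}

{\bf Proof:} Projective $F$--modules lift uniquely to projective
$\Gamma$--modules $P$, and $\Aut P\to\Aut(P/IP)$ is surjective. If $\Gamma M=P$,
then $IP=IM\subset M$, so these lattices $M$ correspond to the sandwiches in
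$P/IP$. Every homomorphism $M\to M'$ extends uniquely to
$\Gamma M\to\Gamma M'$. This gives the bijection. The ring $\End_\Lambda M$ maps
onto the endomorphism algebra of the sandwich. The kernel $\Hom_\Gamma(P,IP)$ is
topologically nilpotent, so decompositions of $1$ into primitive idempotents
correspond to each other, q.e.d.

\medskip
We may therefore speak of strata of lattices. Here $d(M)=\dim\Gamma M/M$. By
Nakayama's lemma, the width of $M$ is the least number of generators of $M$ over
$\Lambda[\nu]$, where $\nu$ runs through the topologically nilpotent
endomorphisms of $M$.

By the theorem of Drozd and Greuel \cite{DG1}, $\Lambda$ is either tame or wild.
In the {\bf tame} case, which for us includes finite type, the indecomposable
lattices of each rank belong to finitely many families with at most one
parameter. In the {\bf wild} case there is a family of lattices over
$k\langle x,y\rangle$ which takes non--isomorphic finite--dimensional modules to
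non--isomorphic lattices. We use the dichotomy in its usual numerical form
(cf.\ \cite{DG2}, \cite[\S3]{DG3}):
\begin{enumerate}
\item[(T)] If $\Lambda$ is tame, then $p(S)\le s(S)$ for every $\Gamma$ and every
stratum $S$.
\item[(W)] If $\Lambda$ is wild and $\Gamma$ is hereditary, there is an integer
$c$ such that for each $n\ge1$ some stratum $S\subset Z(Q,d)$ has $\dim Q\le cn$
and $p(S)\ge n^2$.
\end{enumerate}
Indeed, for any family $\km$ with base $X$ the pairs $(x,M)$ with
$\km(x)\simeq M$ form a constructible subset of $X\times Z(Q,d)$, so one can count
dimensions. In the tame case the lattices of given rank with $s$ summands belong
to finitely many families with $s$ parameters. In the wild case one uses the
$n$--dimensional simple $k\langle x,y\rangle$--modules, which depend on $n^2+1$
parameters.

We can now state the main result.

\begin{theorem}\label{main}
Let $\Gamma$ be a hereditary overring of $\Lambda$. Put
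$\theta_m=\lct(\fa_m)-m$ and $\theta=\lim_m\theta_m$.
\begin{enumerate}
\item[(1)] $\Lambda$ is of finite type if and only if $\theta>0$. In this case
$\theta_m=1/d_{\max}$ for all large $m$, where $d_{\max}$ is the maximum of
$\dim\Gamma M/M$ over the indecomposable lattices.
\item[(2)] $\Lambda$ is tame of infinite type if and only if $\theta=0$.
\item[(3)] $\Lambda$ is wild if and only if $\theta_m<0$ for some $m$. In this
case there is an $\varepsilon>0$ such that $\theta_m\le-\varepsilon m$ for all
large $m$.
\end{enumerate}
Thus $\Lambda$ is tame if and only if $\fa_m^m$ is log canonical for every $m$.
\end{theorem}

{\bf Proof:} If $\Lambda$ is tame, all $\theta_m$ are non--negative by (T) and
Theorem \ref{formula}. Let $\Lambda$ be wild and take the stratum of (W) with
$n>c$. Its width, $s(S)$ and $d(S)$ are at most $cn$, and $d(S)\ge1$ since
$p(S)>0$. Hence
\[
\theta_{cn}\le\frac{cn-n^2}{cn}=1-\frac nc .
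\]
As $\theta_m$ is non--increasing, this proves (3).

Suppose that $\Lambda$ is of finite type. Then $p(S)=0$ and
$d(S)\le s(S)d_{\max}$ for every stratum. Equality holds for the orbit of some
indecomposable lattice. So $\theta_m=1/d_{\max}$ as soon as $m$ is at least the
width of this lattice.

Conversely, let $\theta>0$. A stratum of indecomposable sandwiches with $d\ge1$
satisfies $1-p\ge\theta d$. Hence it is a single orbit, and $d\le1/\theta$. We
claim that $\dim Q$ is bounded too. The $F$--submodule
$M'=\{q\in Q\mid Fq\subset M\}$ has codimension at most $d\dim F$. Write
$Q=Q_1\oplus Q_2$, where $Q_1\to Q/M'$ is a projective cover and $Q_2\subset M'$.
Then $M=(M\cap Q_1)\oplus Q_2$, so $Q_2=0$ and $\dim Q\le d(\dim F)^2$. Therefore
there are only finitely many indecomposable sandwiches with $d\ge1$. Those with
$d=0$ are the indecomposable projective $F$--modules. This proves (1), and (2)
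follows from (1) and (3), q.e.d.

\medskip
{\bf Examples}:
\begin{enumerate}
\item Let $\Lambda=k[[z^2,z^5]]$, $\Gamma=k[[z]]$ and $I=(z^4)$. For
$T=a+bz+cz^2+ez^3$ one finds $\fa_1=(a^2,\,ab,\,b^2,\,bc-ae)$. Its threshold is
$3/2$, in accordance with $d_{\max}=\dim\Gamma/\Lambda=2$.
\item Let $\Lambda$ be the singularity of $n\ge3$ coordinate axes, so that
$F=k^n$ and $B=k$. A point of $Y_2$ is an $n$--tuple of $2\times2$ matrices. The
tuples of singular matrices form a subvariety of codimension $n$, at whose general
point $L(T)$ has corank $n-2$. Blowing it up gives $\lct(\fa_2)\le n/(n-2)$. This
is less than $2$ for $n\ge5$, and we recover the wildness of five axes.
\end{enumerate}

Over the complex numbers the criterion says that certain integrals converge.

\begin{corollary}
Let $k=\C$ and let $\Gamma$ be hereditary. Choose Hermitian metrics on $F$ and
$F/B$. Then $\Lambda$ is tame if and only if
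\[
\int_{M_m(F)}\det\bigl(L(T)L(T)^*\bigr)^{-c}\,e^{-|T|^2}\,dT<\infty
\qquad\text{for all $m$ and all $0<c<m$.}
\]
\end{corollary}

{\bf Proof:} By the Cauchy--Binet formula the determinant is the sum of the
squared absolute values of the maximal minors. Its power $-c$ is locally
integrable exactly for $c<\lct(\fa_m)$ (cf.\ \cite[\S9.3.D]{La}). By homogeneity,
local integrability is equivalent to the convergence of the integral, q.e.d.

\medskip
The fact that the threshold is attained gives a statement of Brauer--Thrall type.

\begin{corollary}
Let {\rm char}\,$k=0$. If $\Lambda$ has infinitely many non--isomorphic
indecomposable lattices of width $\le m$, then it has infinitely many
non--isomorphic lattices of width $\le m$ and of one and the same rank.
\end{corollary}

{\bf Proof:} Take $\Gamma$ hereditary. We may suppose that the ranks of the given
lattices are unbounded. By the estimate $\dim Q\le d(\dim F)^2$ above, so are the
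numbers $d$. Their orbits show that $\theta_m\le0$. A stratum $S$ at which the
infimum of Theorem \ref{formula} is attained then has $p(S)\ge s(S)\ge1$, q.e.d.

\section{Families of algebras}

In this section char\,$k=0$.

\begin{definition}
A {\bf family of pairs} on a variety $X$ consists of a locally free coherent
sheaf of $\ko_X$--algebras $\kf$ and a subalgebra $\kb\subset\kf$ such that
$\kf/\kb$ is locally free of positive rank. It {\bf represents} the CM--algebras
$\Lambda(x)$ with overrings $\Gamma(x)$ if each pair $\kb(x)\subset\kf(x)$ has the
form $\Lambda(x)/I(x)\subset\Gamma(x)/I(x)$.
\end{definition}

This is the form in which families enter the proofs of \cite[\S4]{DG3}. There a
family over a smooth curve is supplied with a family of overrings, and one
factors out the largest common ideal. The overrings need not be hereditary at the
special points.

\begin{theorem}\label{semi}
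For every family of pairs and every $m$, the function
$\theta_m(x)=\theta_m(\kb(x),\kf(x))$ is lower semicontinuous, in the sense that
all the sets $\{x\mid\theta_m(x)<c\}$ are closed. In particular, the set
\[
X_m=\{x\in X\mid p(S)>s(S)\text{ for some stratum $S$ of width $\le m$ over }x\}
\]
is closed, although no bound is imposed on the dimension of the sandwiches.
\end{theorem}

{\bf Proof:} Locally on $X$ choose bases of $\kf$ and $\kf/\kb$. The entries of
the matrix $L(T)$ are linear forms in $T$ whose coefficients are regular functions
of $x$. So the ideals $\fa_m(x)$ form an algebraic family, and Theorem
\ref{must}(c) applies. By Theorem \ref{formula},
$X_m=\{x\mid\theta_m(x)<0\}$, q.e.d.

\begin{corollary}\label{wildlocus}
Let a family of pairs represent the CM--algebras $\Lambda(x)$. Then $\Lambda(x)$
is wild at every point of the closed sets $X_1\subset X_2\subset\dots$\,. If
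$\Lambda(x)$ is wild and $\Gamma(x)$ is hereditary, then $x$ lies in one of them.
In particular, if $\Lambda(x_0)$ is tame, then for each $m$ there is one
neighbourhood of $x_0$ over which $p(S)\le s(S)$ for all strata of width $\le m$,
of all ranks.
\end{corollary}

This follows at once from Theorem \ref{semi}, (T) and (W). Note also that
$\theta_m$ can be computed from a log resolution of $\fa_m$. So a single finite
computation decides the inequality $p\le s$ for all strata of width $\le m$.

\section{Some analogues}

\subsection*{Finite--dimensional algebras}

Let $A$ be an algebra of finite dimension $a$ over $k$, of any characteristic.
Denote by $\rep(A,n)$ the variety of $A$--module structures on $k^n$. With
$E=M_n(k)$ we are again in the situation of \S1. The {\bf width} of a module $M$
is the least number of generators of $M$ over $A[\nu]$, where $\nu$ runs through
its nilpotent endomorphisms. Put
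\[
\theta_m(A)=\inf\Bigl\{\frac{s(S)-p(S)}{n}\Bigm| n\ge1,\
S\subset\rep(A,n)\text{ a stratum of width}\le m\Bigr\}.
\]
For $r\ge m$ let $Y=M_{r\times m}(A)$, and let $\fb_{m,r}$ be the ideal of maximal
minors of the $k$--linear map $A^r\to A^m$, $v\mapsto vT$.

\begin{theorem}\label{alg}
We have $\lct(\fb_{m,r})\ge r-m+\theta_m(A)$, with equality if $r\ge ma$.
Moreover,
\[
\lim_{m\to\infty}\theta_m(A)=
\begin{cases}
1/n_{\max} & \text{if $A$ is of finite type,}\\
0 & \text{if $A$ is tame of infinite type,}\\
-\infty & \text{if $A$ is wild,}
\end{cases}
\]
where $n_{\max}$ is the largest dimension of an indecomposable module. Thus $A$ is
tame if and only if $\fb_{m,r}^{\,r-m}$ is log canonical for all $r\ge m$.
\end{theorem}

{\bf Proof:} Let $\kx$ be the variety of triples $(M,\nu,\mu)$, where
$M\in\rep(A,n)$, $\nu\in\Nil M$, and $\mu\in M^m$ generates $M$ over $A[\nu]$. By
Proposition \ref{inertia},
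\[
\dim\kx=n^2+\max_S\,\bigl(p(S)-s(S)\bigr)+mn,
\]
the maximum being taken over the strata of width $\le m$. Let $K$ be the kernel of
the epimorphism $A[[t]]^m\to M$ defined by such a triple. For $N>n$ we have
$t^NA[[t]]^m\subset tK$. Let $\kw$ be the set of all $(M,\nu,\mu,T\bmod t^N)$ such
that the $r$ rows of $T$ generate $K$.

Each non--empty fibre of $\kw\to\kx$ has dimension $r(mNa-n)=N\dim Y-rn$. If
$r\ge ma$, no fibre is empty, because $K$ is a free $k[[t]]$--module of rank $ma$.
By (\ref{order}), the projection of $\kw$ to the last factor is the truncation of
the cylinder $C_n=\{T\mid\ord_T\fb_{m,r}=n\}$. Its fibre over $T$ is the set of
bases of $\Coker T$, of dimension $n^2$. Hence
\[
\codim C_n\ge rn+n^2-\dim\kx=(r-m)n+\min_S\,\bigl(s(S)-p(S)\bigr),
\]
with equality if $r\ge ma$. Lemma \ref{exact} with $h=1$ gives the first
assertion.

By Drozd's theorem \cite{Dr}, $A$ is tame or wild, and the analogues of (T) and
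(W) hold (cf.\ \cite{Pe}). As in Theorem \ref{main}, the limit $\theta$ is
non--negative in the tame case, $-\infty$ in the wild case and $1/n_{\max}$ for
finite type. If $\theta>0$, every stratum of indecomposable modules is one orbit
and has $n\le1/\theta$. So $A$ is of finite type, q.e.d.

\medskip
For $A=k$ this is the classical value $r-m+1$ for the maximal minors of a generic
matrix (cf.\ \cite{Do}). In general, every classification of modules now computes
thresholds. For $r\ge ma$ we get $r-m+1/l$ if $A=k[x]/(x^l)$, and $r-m$ if
$A=k[x,y]/(x^2,y^2)$.

\subsection*{Singularities of module varieties}

Let $A$ be tame. For a stratum $S\subset\rep(A,n)$ and $M\in S$ we have
\[
\dim S=n^2-\dim\End M+p(S)\le n^2 .
\]
Equality means that $\End M=k^s$ and $p(S)=s$. This is the case, for instance, for
every one--parameter family of modules with $\End M=k$.

\begin{theorem}\label{DB}
Let $A$ be tame and {\rm char}\,$k=0$. Let $Z$ be any union of irreducible
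components of dimension $n^2$ of $\rep(A,n)$. Then $Z$ has Du Bois singularities.
In particular, it is seminormal.
\end{theorem}

{\bf Proof:} Take $m=n$, $r>ma$ and $u=r-m$. By Theorem \ref{alg}, $\fb^u$ is log
canonical, where $\fb=\fb_{m,r}$. Let $Y^\circ\subset Y$ be the locally closed
subvariety of matrices whose cokernel has dimension $n$. These cokernels form a
vector bundle on $Y^\circ$, and its bundle of bases maps to $\rep(A,n)$. Let
$\kw$ be the preimage of $Z$. It is a Zariski locally trivial $GL_n$--bundle over
a closed subvariety $Y_Z\subset Y^\circ$. In particular, $Y_Z$ is open in its
closure $\overline{Y}_Z\subset Y$.

A point of $\kw$ can also be described as a module $M\in Z$, together with $m$
generators of $M$ and $r$ generators of the kernel of $A^m\to M$. So $\kw\to Z$ is
surjective with irreducible fibres, and $\kw$ is locally an open subset of the
product of $Z$ with an affine space of dimension $mn+r(ma-n)$. The Du Bois
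property is local and is not affected by taking products with smooth varieties.
Hence it is enough to prove that $\overline{Y}_Z$ is Du Bois.

Each irreducible component $V$ of $\overline{Y}_Z$ has dimension
$n^2+mn+r(ma-n)-n^2$, that is, codimension $un$ in $Y$. At its general point the
matrix has corank $n$, so $\fb$ vanishes along $V$ to order at least $n$. Blowing
up $V$ gives a divisor $D$ with centre $V$ such that
\[
k_D+1=un\le u\cdot\ord_D\fb .
\]
Put $\Delta=\frac12\sum_{i=1}^{2u}\Delta_i$, where the $\Delta_i$ are the divisors
of general linear combinations of the maximal minors. By Bertini's theorem on a
log resolution of $\fb$, the pair $(Y,\Delta)$ is log canonical. We have
$\ord_D\Delta\ge u\cdot\ord_D\fb\ge k_D+1$, so $V$ is a log canonical centre of
this pair. By the theorem of Koll\'ar and Kov\'acs \cite[Theorem 1.4]{KK}, any
union of log canonical centres of a log canonical pair is Du Bois, q.e.d.

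\medskip
Tameness is essential here. Take the quiver with four vertices in a row and three
arrows $x,y,z$ from each vertex to the next. Impose the commutativity relations
and $y^2z=x^3$. The indecomposable modules of dimension vector $(1,1,1,1)$ are
parametrized by a cuspidal cubic. They give a component of dimension $4^2$ which
is not seminormal.

\subsection*{Bimodules}

Let $V\ne0$ be a finite--dimensional $A$--bimodule. Its {\bf elements} are the
points $w$ of the spaces $V(P)=\Hom_A(P,V\otimes_AP)$, where $P$ is finitely
generated projective (cf.\ \cite[\S5]{DG3}). We consider them up to isomorphism,
that is, under $G=\Aut_AP$. Here
$\End w=\{f\in\End_AP\mid(1\otimes f)w=wf\}$. The width of $w$ is the least number
of generators of $P$ over $A[\nu]$ with $\nu\in\Nil w$. By \cite{Dr}, the bimodule
is tame exactly when $p\le s$ for all strata. Let $\fc_m$ be the ideal on $M_m(A)$
of maximal minors of the map
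\[
M_m(V)\oplus M_m(V)\longrightarrow M_m(V),\qquad(v,v')\longmapsto Tv-v'T .
\]

\begin{theorem}
The ideal $\fc_m$ is log canonical if and only if $p(S)\le s(S)$ for all strata of
width $\le m$. Thus $V$ is tame if and only if $\lct(\fc_m)\ge1$ for all $m$.
\end{theorem}

{\bf Proof:} Use the notation of \S3 with $F=A$. Let $T$ be an arc with
$h(T)\ne0$, and put $P=Q_T$ and $W=V\otimes_AP$. The space $\Hom_{A[t]}(P,W)$ is
the kernel of $T$ acting on $W^m$. As $W$ is finite--dimensional, the kernel has
the same dimension as the cokernel. This cokernel is
$M_m(V[[t]])/(TM_m(V[[t]])+M_m(V[[t]])T)$. So by (\ref{order}), $\ord_T\fc_m$ is
the dimension of the space of elements $w\in V(P)$ commuting with $t$.

Fix $P$. Let $U_c$ be the set of nilpotent $\nu\in\End_AP$ such that $P$ has $m$
generators over $A[\nu]$ and the elements commuting with $\nu$ form a space of
dimension $c$. Repeat the proof of Proposition \ref{codim}, with $\kx$ the set of
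pairs $(\nu,\mu)$, where $\nu\in U_c$ and $\mu\in P^m$ generates $P$. Now
$\dim\kx=\dim U_c+m\dim P$. So the cylinder of arcs with $Q_T\simeq P$ and
$\ord_T\fc_m=c$ has codimension $\dim G-\dim U_c$. By Lemma \ref{exact},
$\lct(\fc_m)\ge1$ if and only if $\dim U_c+c\le\dim G$ for all $P$ and $c$. But
$\max_c(\dim U_c+c)$ is the dimension of the set of all pairs $(w,\nu)$ in
question. By Proposition \ref{inertia} it equals $\dim G+\max_S(p(S)-s(S))$,
q.e.d.

\subsection*{Remark}

Let char\,$k=0$, and consider a family of finite--dimensional algebras, of
bimodules, or of CM--algebras represented with hereditary overrings. By the above
theorems and Theorem \ref{must}(c), its wild locus is the union of the closed sets
on which the $m$--th ideal fails the log canonical condition. Hence tameness is
open in the family provided that one value of $m$ detects all its wild members.
Over an uncountable field the converse holds too. The Wild--Rank Conjecture of Han
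\cite{Ha} asks for a bound on the dimension of the modules which exhibit wildness.
We see that for openness a bound on their width is enough. We have not proved such
a bound. For curve singularities it follows from \cite{DG2}, as the wild families
constructed there have bounded rank.

\end{document}
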